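\documentclass[reqno,11pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cR}{{\mathcal R}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Cantor spectrum via reflection]{Cantor Spectrum via Schwarz Reflection for the Mosaic Almost Mathieu Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that the mosaic almost Mathieu operator has Cantor
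spectrum at every nonzero coupling. He, Shan and Wang proved this for
Diophantine frequencies; the argument here covers all irrational frequencies.
On an interval of spectrum, certain normalized Fourier coefficients of the Green
function would have real part one, while Aubry duality makes them exponentially
small off the real axis. Schwarz reflection and the sub-mean value inequality
show that this is impossible. No reducibility, localization, rotation number or
gap-opening theorem is used.
\end{abstract}

\maketitle

\noindent Keywords: Cantor spectrum; Green function; Aubry duality; Kotani theory.

\section{Introduction}

A quasiperiodic Schr\"odinger operator on $\ell^2(\Z)$ is the discrete Laplacian
plus a potential sampled along an irrational rotation of $\T=\R/\Z$. Its
spectrum is compact and has no isolated points, so it is a Cantor set exactly
when it contains no interval. For the almost Mathieu operator (AMO)
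\[
 [H_{\mu,\beta,\theta}u](n)=u(n+1)+u(n-1)+2\mu\cos2\pi(\theta+n\beta)\,u(n),
\]
the task of excluding intervals is known as the Ten Martini Problem.

\subsection{History and main result}
The \emph{mosaic AMO} keeps the cosine potential on every second site:
\begin{equation}\label{eq:mosaic}
\begin{gathered}
 [\cH_\theta u](n)=u(n+1)+u(n-1)+v_\theta(n)u(n),\\
 v_\theta(n)=\begin{cases}
 2\lambda\cos2\pi(\theta+n\alpha),& n\text{ even},\\
 0,& n\text{ odd}.
 \end{cases}
\end{gathered}
\end{equation}
It was proposed in \cite{WXZ} as a model with exact mobility edges, whose
existence was proved in \cite{WXYZZ}. He, Shan and Wang
\cite[Theorem~1.1]{HSW} showed that its spectrum is a Cantor set when $\alpha$
is Diophantine and $\lambda\neq0$. We give a simpler proof, which needs no
arithmetic condition.

\begin{theorem}\label{thm:main}
Let $\alpha\in\R\setminus\Q$ and $\lambda\in\R\setminus\{0\}$. For every
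$\theta\in\T$, the spectrum of $\cH_\theta$ is a Cantor set.
\end{theorem}

\begin{remark}
We do not determine which of the gaps allowed by gap labeling are open. The
central one is closed, as observed in \cite{HSW}.
\end{remark}

For the AMO itself, Choi, Elliott and Yui \cite{CEY} treated Liouville
frequencies, Puig \cite{Puig} treated Diophantine frequencies at noncritical
coupling, and Avila and Jitomirskaya \cite{AJ} completed the solution. The dry
version, that all allowed gaps are open, is due to Avila, You and Zhou \cite{AYZ}
at noncritical coupling and to Borgnia and Faust \cite{BF} at every nonzero
coupling. For recent results on more general analytic potentials, see
\cite{GJY,GJYs,HSY}.

The proof in \cite{HSW} transfers gaps from the AMO to the mosaic model. It
relates the density of states to two rotation numbers, quotes from \cite{LYZZ}
that a resonant subcritical AMO cocycle is reducible to a nontrivial parabolic
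matrix, and opens a gap by a cone criterion. The transfer can be shortened by
quoting the dry theorem, but the creation of gaps is then still left to the
quoted result. The shortest proof of the dry theorem that we know, in \cite{BF},
combines the Bourgain--Jitomirskaya formula for the Lyapunov exponent \cite{BJ},
a theorem opening each gap at small coupling, and a continuation in the coupling.

Of these ingredients we use only the first: the Lyapunov exponent of the AMO
vanishes on the spectrum when $|\mu|\le1$. This fact predates the solution of the
Ten Martini Problem and asserts nothing about gaps; it is equally true of the
free Laplacian. All the results we quote are listed in Theorem~\ref{thm:known}.

\subsection{Major difficulties}
There are three points to handle.

First, eliminating the odd sites, as in \cite{HSW}, turns $\cH_\theta$ at energy
$E$ into an AMO with coupling $\lambda E$. The coupling moves with the energy, so
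Cantor spectrum at each fixed coupling is not enough. We therefore allow all the
coefficients of the AMO to be complex, and let them depend on a complex energy.

Second, a hypothetical interval of spectrum must be turned into analytic
information, on either side of the mobility edges $\pm\lambda^{-1}$. As in
\cite{AJ,GJY}, we use Kotani theory to continue the Green function through the
interval. The estimate we need is that of Kotani and Simon \cite{Kot,Sim}, for
potentials that depend monotonically on the energy; compare \cite{AK}. We include
its proof.

Third, one must reach a contradiction. This is where small divisors usually
enter. We use instead the recurrence satisfied by the Fourier coefficients
$\gamma(n,k)$ of the Green function. Riedel \cite{Rie} studied this recurrence
and its special solutions, and its behavior along the diagonals $|n|=|k|$ is also
central to \cite{BF}. Here it shows that $\gamma(n+1,n)$, suitably normalized,
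has real part one on the interval, although it is exponentially small at nonreal
energies. A subharmonicity argument, of the kind behind Hartogs' lemma, rules
this out. To our knowledge, this way of concluding is new.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} lists the quoted results and the basic Green function
identities. Section~\ref{sec:duality} derives the recurrence and the decay
estimate. Section~\ref{sec:reflection} continues the diagonal Green function
through an interval of spectrum, and Section~\ref{sec:proof} proves
Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

Fix an irrational $\alpha$. Changing the sign of $\lambda$ amounts to shifting
$\theta$ by $1/2$, so we take $\lambda>0$.

\subsection{Cocycles and Lyapunov exponents}
We write $(X,T)$ for either of the minimal, uniquely ergodic translations
\[
 X=\T,\quad T\theta=\theta+2\alpha;
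 \qquad\qquad
 X=\T\times\Z_2,\quad T(\theta,j)=(\theta+\alpha,j+1).
\]
Integrals over $X$ are taken with respect to the Haar probability measure. The
potential in \eqref{eq:mosaic} is $v_\theta(n)=v(T^n(\theta,0))$, where
$v(\theta,0)=2\lambda\cos2\pi\theta$ and $v(\theta,1)=0$. For $t\in C(X,\C)$, the
Lyapunov exponent is
\[
 L(t)=\inf_{n\ge1}\frac1n\int\log\|A(T^{n-1}\xi)\cdots A(\xi)\|\,d\xi,
 \qquad A=\begin{pmatrix}t&-1\\1&0\end{pmatrix}.
\]
It is nonnegative and upper semicontinuous in $t$.

\begin{theorem}\label{thm:known}
The following statements hold, with $X=\T$ in \textup{(3)} and \textup{(4)}.
\begin{enumerate}
\item The spectrum $\Sigma$ of $\cH_\theta$ does not depend on $\theta$ and has
no isolated points \cite{Pas}, \cite[Chapter~4]{DF}.
\item For real $\mu\ne0$, the spectrum $\Sigma_\mu$ of $H_{\mu,2\alpha,\theta}$
does not depend on $\theta$, and $\Sigma_\mu=\mu\,\Sigma_{1/\mu}$ \cite{AS}.
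\item $L(E-2\mu\cos2\pi\theta)\ge\log|\mu|$ for all $E\in\C$ and
$\mu\in\C\setminus\{0\}$ \cite{Her}.
\item $L(E-2\mu\cos2\pi\theta)=0$ if $\mu$ is real, $0<|\mu|\le1$ and
$E\in\Sigma_\mu$ \cite[Corollary~2]{BJ}.
\end{enumerate}
\end{theorem}

Herman's proof of (3) does not require real parameters. With
$w=e^{2\pi i\theta}$, the matrix $wA$ is a polynomial in $w$ equal to
$\operatorname{diag}(-\mu,0)$ at $w=0$, and one applies the sub-mean value
inequality to the logarithm of the norm of its iterates.

\subsection{Green functions}\label{sec:green}
Let $b\in\C\setminus\{0\}$ and $t\in C(X,\C)$ satisfy $\im t\ge2|\im b|+\eta$ for
some $\eta>0$, and put
\[
 [P_\xi u](n)=t(T^n\xi)u(n)-b\,\big(u(n+1)+u(n-1)\big),\qquad\xi\in X.
\]
Then $\im\langle P_\xi u,u\rangle\ge\eta\|u\|^2$. Hence $P_\xi$ and its
restrictions to half-lines have inverses of norm at most $1/\eta$, whose diagonal
entries have negative imaginary part. Define
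\begin{gather*}
 G_\xi(n)=P_\xi^{-1}(n,0),\qquad g(\xi)=G_\xi(0),\\
 p(\xi)=b\,(P_\xi|_{[1,\infty)})^{-1}(1,1),\qquad
 q(\xi)=b\,(P_\xi|_{(-\infty,-1]})^{-1}(-1,-1).
\end{gather*}
The functions $g,p,q$ are continuous and nowhere zero, and they depend
holomorphically on $t$ and $b$. The Schur complement formula gives
\begin{equation}\label{eq:riccati}
 \frac b{p\circ T^{-1}}=t-bp,\qquad \frac b{q\circ T}=t-bq,\qquad
 \frac1g=t-bp-bq,
\end{equation}
and $G_\xi(n+1)=p(T^n\xi)G_\xi(n)$ for $n\ge0$. In particular,
\begin{equation}\label{eq:twog}
 bg=\frac{q\circ T}{1-p\,(q\circ T)},\qquad
 b\,(g\circ T)=\frac{p}{1-p\,(q\circ T)}.
\end{equation}
We also have, uniformly in $\xi$,
\begin{equation}\label{eq:decay}
 \lim_{n\to+\infty}\frac1n\log|G_\xi(n)|=\int\log|p|=\int\log|q|=-L(t/b).
\end{equation}
Indeed, the first equality is unique ergodicity, and the second follows from
\eqref{eq:twog}. By \eqref{eq:riccati}, the matrix $A$ associated with $t/b$ maps
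$(p\circ T^{-1},1)^{\mathsf T}$ to $(p\circ T^{-1})\,(p,1)^{\mathsf T}$. The
cocycle is thus conjugate to a triangular one, and $L(t/b)=|\int\log|p||$. The
integral is nonpositive because $G_\xi$ is bounded.

\section{Aubry duality for the Green function}\label{sec:duality}

For $(a,b,c)\in\C^3$, let
\[
 [P^{a,b,c}_\theta u](n)=\big(a-2c\cos2\pi(\theta+2n\alpha)\big)u(n)
 -b\,\big(u(n+1)+u(n-1)\big).
\]
Call the triple \emph{admissible} if $bc\ne0$ and
\[
 \eta:=\im a-2|\im b|-2|\im c|>0.
\]
This condition is symmetric in $b$ and $c$. For an admissible triple,
Section~\ref{sec:green} applies with $X=\T$, and we set
\[
 \gamma(n,k)=\gamma^{a,b,c}(n,k)
 =\int_\T G^{a,b,c}_\theta(n)\,e^{-2\pi ik(\theta+n\alpha)}\,d\theta,
 \qquad n,k\in\Z.
\]
Note that $|\gamma(n,k)|\le1/\eta$.

\begin{lemma}\label{lem:recurrence}
For an admissible triple, $\gamma$ is even in each variable,
$\gamma^{a,b,c}(n,k)=\gamma^{a,c,b}(k,n)$, and
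\begin{equation}\label{eq:recurrence}
\begin{split}
 a\gamma(n,k)&-b\cos(2\pi k\alpha)\big[\gamma(n+1,k)+\gamma(n-1,k)\big]\\
 &-c\cos(2\pi n\alpha)\big[\gamma(n,k+1)+\gamma(n,k-1)\big]
 =\delta_{n,0}\,\delta_{k,0}.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Put $\omega=e^{2\pi i\alpha}$. Multiplying
$[P_\theta G_\theta](n)=\delta_{n,0}$ by $e^{-2\pi ik(\theta+n\alpha)}$ and
integrating gives
\begin{equation}\label{eq:harper}
\begin{split}
 a\gamma(n,k)&-b\big[\omega^{k}\gamma(n+1,k)+\omega^{-k}\gamma(n-1,k)\big]\\
 &-c\big[\omega^{-n}\gamma(n,k+1)+\omega^{n}\gamma(n,k-1)\big]
 =\delta_{n,0}\,\delta_{k,0}.
\end{split}
\end{equation}
By Parseval's identity, $\gamma\in\ell^2(\Z^2)$. Each bracket defines a
self-adjoint operator of norm at most $2$ on this space. Since $\eta>0$, it
follows that \eqref{eq:harper} has only one solution in $\ell^2(\Z^2)$. The
function $(n,k)\mapsto\gamma(-k,n)$ solves \eqref{eq:harper} with $b$ and $c$
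exchanged, so
\[
 \gamma^{a,c,b}(n,k)=\gamma^{a,b,c}(-k,n).
\]
Applying this twice gives $\gamma(n,k)=\gamma(-n,-k)$. Moreover, $P_\theta$ is a
symmetric matrix, so $G_\theta(n)=G_{\theta+2n\alpha}(-n)$, which gives
$\gamma(n,k)=\gamma(-n,k)$. This proves the first two assertions. Averaging
\eqref{eq:harper} at $(n,k)$ and at $(n,-k)$ yields \eqref{eq:recurrence}.
\end{proof}

\begin{lemma}\label{lem:small}
For an admissible triple,
\[
 \limsup_{n\to\infty}\frac1n\log|\gamma(n+1,n)|<\log|c/b|.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:recurrence},
$|\gamma^{a,b,c}(n+1,n)|\le\sup_\theta|G^{a,c,b}_\theta(n)|$. By
\eqref{eq:decay}, the upper limit is therefore at most $-\widehat L(a)$, where
\[
 \widehat L(a)=L\big((a-2b\cos2\pi\theta)/c\big)=-\int\log|p^{a,c,b}|.
\]
For fixed $b$ and $c$, this is a harmonic function of $a$ on the half-plane
$\eta>0$. It is at least $\log|b/c|$ by Theorem~\ref{thm:known}(3), and it is not
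constant, since $|p^{a,c,b}|\le|c|/\eta$. The minimum principle gives
$\widehat L(a)>\log|b/c|$.
\end{proof}

\section{Zero Lyapunov exponent and reflection}\label{sec:reflection}

Let $D$ be an open disc centered on the real axis. Write $z=x+iy$,
$I=D\cap\R$ and $D_+=D\cap\{y>0\}$. Let $\cR$ be the set of holomorphic functions
on $D_+$ that extend holomorphically to $D$ with purely imaginary values on $I$.

We use the Schwarz reflection principle in its standard harmonic form: a harmonic
function on $D_+$ that tends to zero at every point of $I$ extends harmonically to
$D$. Consequently, a holomorphic function on $D_+$ whose real part tends to zero
at every point of $I$ belongs to $\cR$; see \cite[Theorem~11.14]{Rud}.

\begin{lemma}[Kotani's estimate]\label{lem:kotani}
Let $z\mapsto t_z\in C(X,\C)$ be holomorphic on $D$, with $t_x$ real and
$L(t_x)=0$ for $x\in I$. Suppose that $\im t_z\ge\kappa y$ on $D_+$ for some
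$\kappa>0$. Let $g_z$ be the function $g$ of Section~\ref{sec:green} for $t=t_z$
and $b=1$. Then
\[
 \int|\re g_{x+iy}|=O(\sqrt y\,)\qquad\text{as }y\downarrow0,
\]
locally uniformly in $x\in I$.
\end{lemma}

\begin{proof}
Write $L=L(t_z)$, and let primes denote derivatives in $z$. The functions
$s=\im t$, $Y_p=-\im p$ and $Y_q=-\im q$ are positive. Taking imaginary parts in
\eqref{eq:riccati} gives
\[
 \frac{Y_p}{|p|^2}\circ T^{-1}=s+Y_p,\qquad
 \frac{Y_q}{|q|^2}\circ T=s+Y_q,\qquad
 \frac{|\im g|}{|g|^2}=s+Y_p+Y_q.
\]
Integrate the logarithms of the first two identities. By \eqref{eq:decay} and the
inequality $\log(1+s/Y)\ge s/(Y+s/2)$,
\begin{align*}
 4L&=\int\log\Big(1+\frac s{Y_p}\Big)+\int\log\Big(1+\frac s{Y_q}\Big)\\
 &\ge\int\Big(\frac s{Y_p+s/2}+\frac s{Y_q+s/2}\Big)
 \ge\int\frac{4s}{s+Y_p+Y_q}.
\end{align*}
That is,
\begin{equation}\label{eq:kotani}
 \int s\,\frac{|g|^2}{|\im g|}\le L.
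\end{equation}

Next, differentiating $t=p+1/(p\circ T^{-1})$ and using \eqref{eq:twog}, we get
\[
 \int t'g=\int p'\Big(g-\frac{g\circ T}{p^2}\Big)=-\int\frac{p'}p.
\]
Hence the function $L=-\int\log|p|$, which is harmonic on $D_+$, satisfies
\begin{equation}\label{eq:derivative}
 \partial_yL=-\im\int t'g.
\end{equation}

Since $L$ is nonnegative, upper semicontinuous and zero on $I$, it tends to zero
at every point of $I$. So $L|_{D_+}$ extends harmonically to $D$, and
\[
 L=O(y),\qquad L-y\,\partial_yL=O(y^2).
\]
These bounds, and those below, are locally uniform in $x$. From
\eqref{eq:kotani} and $s\ge\kappa y$ we obtain $\int|g|=O(1)$. As $t_x$ is real,
$yt'=s+O(y^2)$, and so \eqref{eq:derivative} gives
$y\,\partial_yL=\int s|\im g|+O(y^2)$. Subtracting this from \eqref{eq:kotani},
\[
 \kappa y\int\frac{(\re g)^2}{|\im g|}\le L-\int s|\im g|=O(y^2).
\]
The Cauchy--Schwarz inequality and $\int|\im g|=O(1)$ finish the proof.
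\end{proof}

We now apply the lemma to the mosaic operator on one side of the mobility edges,
and to its dual on the other.

\begin{proposition}\label{prop:reflect}
Suppose that $I\subset\Sigma\setminus\{0,\pm\lambda^{-1}\}$. For $z\in D$, put
\begin{equation}\label{eq:triple}
 (a,b,c)=\begin{cases}
 (z-2/z,\ 1/z,\ \lambda)&\text{if }|\lambda x|<1\text{ on }I,\\
 (z-2/z,\ \lambda,\ 1/z)&\text{if }|\lambda x|>1\text{ on }I.
 \end{cases}
\end{equation}
For $z\in D_+$, this triple is admissible with $\eta=y$. For every $k\in\Z$, the
function $z\mapsto\gamma(0,k)$ belongs to $\cR$.
\end{proposition}

\begin{proof}
In both cases $\eta=y+2y/|z|^2-2y/|z|^2=y$.

Split $\ell^2(\Z)$ into even and odd sites. The odd block of $z-\cH_\theta$ is
$z$ times the identity, and its Schur complement is
$P_\theta^{z-2/z,\,1/z,\,\lambda}$. For $z\ne0$, this operator is therefore
invertible exactly when $z-\cH_\theta$ is, and its inverse is then the even block
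of $(z-\cH_\theta)^{-1}$. Since
$xP_\theta^{x-2/x,\,1/x,\,\lambda}=x^2-2-H_{\lambda x,2\alpha,\theta}$,
Theorem~\ref{thm:known}(2) gives
\begin{equation}\label{eq:inspectrum}
 x^2-2\in\Sigma_{\lambda x},\qquad
 \frac{x^2-2}{\lambda x}\in\Sigma_{1/(\lambda x)},\qquad x\in I.
\end{equation}

Suppose that $|\lambda x|<1$ on $I$. Take $X=\T\times\Z_2$ and $t_z=z-v$. If
$\cH_\theta u=xu$, then $j\mapsto u(2j)$ solves the eigenvalue equation of
$H_{\lambda x,2\alpha,\theta}$ at energy $x^2-2$, and
$u(2j-2)=xu(2j-1)-u(2j)$. Thus the two-step transfer matrix of $\cH_\theta$ is
conjugate, by a constant matrix, to the transfer matrix of this AMO. By
\eqref{eq:inspectrum} and Theorem~\ref{thm:known}(4), $L(t_x)=0$ on $I$. So
Lemma~\ref{lem:kotani} applies, and here $G^{a,b,c}_\theta(0)=g_z(\theta,0)$.

Suppose that $|\lambda x|>1$ on $I$. Take $X=\T$ and
\[
 t_z(\theta)=\frac{a-2c\cos2\pi\theta}{b}
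 =\frac1\lambda\Big(z-\frac{2+2\cos2\pi\theta}{z}\Big).
\]
Then $\im t_z\ge y/\lambda$ on $D_+$, and $L(t_x)=0$ on $I$ by
\eqref{eq:inspectrum} and Theorem~\ref{thm:known}(4). So Lemma~\ref{lem:kotani}
applies again, and here $G^{a,b,c}_\theta(0)=g_z(\theta)/\lambda$.

In either case, evenness in $k$ gives
\[
 \re\gamma(0,k)=\int_\T\re G^{a,b,c}_\theta(0)\cos2\pi k\theta\,d\theta
 =O(\sqrt y\,)
\]
locally uniformly in $x\in I$. By reflection, $\gamma(0,k)\in\cR$.
\end{proof}

\section{Proof of Cantor spectrum}\label{sec:proof}

By Theorem~\ref{thm:known}(1), it is enough to show that $\Sigma$ contains no
interval. Suppose that it does. Choose a disc $D$, with center $x_0\in\R$, such
that $I\subset\Sigma\setminus\{0,\pm\lambda^{-1}\}$. Define $(a,b,c)$ by
\eqref{eq:triple}, and regard each $\gamma(n,k)$ as a function of $z\in D_+$.

The functions $a$, $b^{\pm1}$ and $c^{\pm1}$ are holomorphic on $D$ and real on
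$I$, so multiplication by any of them preserves the real vector space $\cR$.
Also, $\cos2\pi k\alpha\neq0$ for every $k\in\Z$, because $\alpha$ is irrational.

We claim that
\begin{equation}\label{eq:sector}
 \gamma(n,k)\in\cR\qquad\text{for }0\le n\le k.
\end{equation}
For $n=0$ this is Proposition~\ref{prop:reflect}. Assume that it holds up to $n$,
and let $k\ge n+1$. The right side of \eqref{eq:recurrence} at $(n,k)$ is zero,
and $\gamma(n,k)$ and $\gamma(n,k\pm1)$ lie in $\cR$. Hence
$\gamma(n+1,k)+\gamma(n-1,k)\in\cR$. The second summand lies in $\cR$ if $n\ge1$,
and it equals the first if $n=0$. So $\gamma(n+1,k)\in\cR$, which proves
\eqref{eq:sector}.

Now use \eqref{eq:recurrence} on the diagonal $k=n$, where the two cosines agree.
Together with \eqref{eq:sector} and evenness, it gives
\[
 2b\,\gamma(1,0)+1\in\cR,\qquad
 b\,\gamma(n+1,n)+c\,\gamma(n,n-1)\in\cR\quad(n\ge1).
\]
In terms of
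\[
 f_n=-2b\,(-b/c)^n\,\gamma(n+1,n),
\]
these relations say that $f_0-1\in\cR$ and $f_n-f_{n-1}\in\cR$. Therefore
$f_n-1\in\cR$ for all $n\ge0$. It follows that
\[
 F_n=f_n(2-f_n)=1-(f_n-1)^2
\]
extends holomorphically to $D$, and that it is real and at least $1$ on $I$. In
particular, $|F_n(\bar z)|=|F_n(z)|$. Fix $r>0$ smaller than the radius of $D$.
The sub-mean value inequality gives
\begin{equation}\label{eq:submean}
 0\le\frac1n\log|F_n(x_0)|
 \le\frac1\pi\int_0^\pi\frac1n\log|F_n(x_0+re^{i\phi})|\,d\phi,
 \qquad n\ge1.
\end{equation}

On the open upper semicircle we have $|\gamma(n+1,n)|\le1/y$, and hence
$|f_n|\le C^n/y$ for a constant $C$. The integrands in \eqref{eq:submean} are thus
bounded above by $C'+2|\log(r\sin\phi)|$, which is integrable and independent of
$n$. On the other hand, Lemma~\ref{lem:small} shows that $f_n(z)\to0$
exponentially fast at each $z\in D_+$, so
\[
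 \limsup_{n\to\infty}\frac1n\log|F_n(z)|<0,\qquad z\in D_+.
\]
By the reverse Fatou lemma, the right side of \eqref{eq:submean} has a negative
upper limit. This contradiction proves Theorem~\ref{thm:main}. \qed

\begin{remark}
The same argument reproves the Ten Martini theorem of \cite{AJ}. For
$0<|\mu|\le1$, replace \eqref{eq:triple} by $(a,b,c)=(z,1,\mu)$ and apply
Lemma~\ref{lem:kotani} to $t_z=z-2\mu\cos2\pi\theta$. The case $|\mu|>1$ follows
from Theorem~\ref{thm:known}(2).
\end{remark}

\end{document}
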